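\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\per}[1]{[\![#1]\!]}
\newcommand{\cov}{\operatorname{cov}}

\title{Orientational order and two-step melting for a two-dimensional lattice crystal with defects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a lattice model of a two-dimensional elastic crystal in which dislocations and disclinations occur without restriction. By iterating a Gaussian integration that restores convexity, we prove long-range orientational order and algebraic translational order at low temperature. For large rotational stiffness we show that a hexatic phase separates this solid from the liquid, as predicted by Halperin, Nelson and Young.
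\end{abstract}

\section{Introduction}

We consider a lattice model for the melting of a planar crystal. Each site $x\in\ZZ^2$ carries a displacement $(u_1(x),u_2(x))$ and a local rotation $\omega(x)$. All three variables take values in $\RR/\ZZ$, and we write $\theta=(u_1,u_2,\omega)$. With $\nabla_if(x)=f(x+e_i)-f(x)$, the strains are
\[
s_{11}=\nabla_1u_1,\qquad s_{22}=\nabla_2u_2,\qquad s_{12}=\nabla_1u_2-\omega,\qquad s_{21}=\nabla_2u_1+\omega .
\]
The Hamiltonian, with the inverse temperature absorbed in the elastic modulus $K>0$ and the rotational stiffness $\kappa\ge0$, is
\begin{equation}\label{ham}
2\pi^2\sum_x\Big[K\sum_{i,j}(s_{ij}-n_{ij})^2+\kappa\sum_i(\nabla_i\omega-m_i)^2\Big].
\end{equation}
The integers $n_{ij}(x)$ and $m_i(x)$ describe plastic slip. Their incompatibilities are the dislocations and the disclinations. They are summed over freely, and no core energy is added. The energy is invariant under translations of $u$ and under the linearized rotations
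\begin{equation}\label{rot}
(u_1,u_2,\omega)\longmapsto(u_1-\lambda x_2,\ u_2+\lambda x_1,\ \omega+\lambda).
\end{equation}
Lattice defect models of this kind are due to Kleinert \cite{Kl}. In our version the rotation is an independent variable, as in Cosserat elasticity.

Summing over the slips produces the weights
\begin{equation}\label{vil}
w_J(s)=\sum_{n\in\ZZ}e^{-n^2/2J}e^{2\pi ins}=\sqrt{2\pi J}\sum_{n\in\ZZ}e^{-2\pi^2J(s-n)^2},\qquad w_0=1 .
\end{equation}
For a box $B$, set $\theta=0$ outside $B$ and $B^+=B\cup(B-e_1)\cup(B-e_2)$. The Gibbs distribution $\la\cdot\ra_B$ has density proportional to
\[
\prod_{x\in B^+}\prod_{i,j}w_K(s_{ij}(x))\prod_iw_\kappa(\nabla_i\omega(x)).
\]
The quantities of interest are the translational and orientational correlations
\[
T(x)=\la\cos2\pi(u_1(x)-u_1(0))\ra,\qquad O(x)=\la\cos2\pi(\omega(x)-\omega(0))\ra ,
\]
where $\la\cdot\ra$ is the limit as $B\uparrow\ZZ^2$. We shall see that it exists by monotonicity.

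The theory of Kosterlitz and Thouless \cite{KT}, Halperin and Nelson \cite{HN} and Young \cite{Y} predicts three phases. In the solid, $T$ decays like a power and $O$ does not decay. In the hexatic phase, $T$ decays exponentially and $O$ like a power. In the liquid both decay exponentially. For lattice defect models with large rotational stiffness this sequence was observed numerically in \cite{JK}.

Few parts of this picture have been proved. Mermin \cite{Me} excluded translational long-range order and observed that the harmonic crystal, which has no defects, keeps its orientation. Heydenreich, Merkl and Rolles \cite{HMR} proved orientational order in the presence of isolated point defects. Aumann \cite{Au} allowed dislocations, at the price of parameters that depend on the volume. Order with dislocations at fixed parameters was proved by Bauerschmidt, Conache, Heydenreich, Merkl and Rolles \cite{BC} and by Giuliani and Theil \cite{GT}. Both papers work in three dimensions, where dislocations are lines and a cluster expansion converges. In the plane dislocations are points with a logarithmic interaction. The scalar Coulomb gas was treated by Fr\"ohlich and Spencer \cite{FS}, with later developments in \cite{BPR,OS}. These results do not cover the elastic interaction, under which rows of dislocations form grain boundaries with no long-range stress.

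The aim of this paper is to prove that the model (\ref{ham}) has all three phases. As far as we know, this is the first proof of orientational order in a planar crystal with unrestricted dislocations at fixed parameters.

Our method comes from the work of Cotar, Deuschel and M\"uller \cite{CDM} on non-convex gradient models. Following a suggestion of Pinson, they split a Gaussian field into two independent parts. The first part is so small that its integration is a convex problem, and averaging over it reduces the non-convexity seen by the second. We apply this to the periodic potential that encodes the integrality of the defects, along scales $\ell_{j+1}=\ell_j^{5/4}$. At each scale, the part of the potential that is invariant under affine shifts is controlled by convexity alone. The rest oscillates, and one integration makes it smaller by a power. All bounds are uniform in the field, so there is no large field region. Convexity has been propagated through many scales before for hierarchical models \cite{BB}.

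\section{Main result and outline of the proof}

The letters $c,C$ denote positive absolute constants, $|x|$ is the $\ell^1$ norm on $\ZZ^2$, and $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $\ell^2$.

\begin{thm}\label{main}
There are constants $K_0,K_1,\kappa_0\in(0,\infty)$ such that the following holds for all $x\ne0$.
\begin{enumerate}
\item[(a)] (Solid) If $K\ge K_0$ and $\kappa\ge0$, then
\[
\la\cos2\pi\omega(0)\ra\ge e^{-C/K},\qquad O(x)\ge e^{-C/K},
\]
\[
(1+|x|)^{-C/K}\le T(x)\le(1+|x|)^{-c/K}.
\]
\item[(b)] (Hexatic) If $K\le K_1$ and $\kappa\ge\kappa_0$, then
\[
T(x)\le Ce^{-c|x|},\qquad c(1+|x|)^{-C}\le O(x)\le C(1+|x|)^{-c/\kappa}.
\]
\item[(c)] (Liquid) If $K,\kappa\le K_1$, then $T(x)+O(x)\le Ce^{-c|x|}$.
\end{enumerate}
\end{thm}

\begin{rem}
The difficulty lies in the lower bounds in (a). They show that the continuous symmetry (\ref{rot}) is broken in two dimensions. This is possible because a rotation displaces distant sites by large amounts. Part (b) shows that the effect is lost when dislocations proliferate. Parts (b) and (c) follow from \cite{FS} and classical arguments.
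\end{rem}

\begin{rem}
The theorem concerns linearized elasticity on a lattice, not a system of particles. We do not determine the order of the transitions or the critical exponents.
\end{rem}

\subsection*{Outline of the proof for Theorem \ref{main}}

\subsubsection*{Step 1: Duality and comparison}

For a lattice $\cM$ of any rank in a Euclidean space $X$, and $\sigma\in X$, put
\[
F(\cM,\sigma)=\sum_{m\in\cM}e^{-|m+\sigma|^2/2}\Big/\sum_{m\in\cM}e^{-|m|^2/2}.
\]
Poisson summation gives $F\le1$. Regev and Stephens-Davidowitz \cite[Section 4]{RS} proved that $F$ does not decrease if $\cM$ is replaced by a lattice containing it, or if the norm is replaced by a smaller Euclidean norm. (Lattices of lower rank are limits of lattices of full rank.) We use their results in the following form.

\begin{lemma}\label{mono}
Let $P:X\to X'$ be a linear contraction that maps $\cM$ into a lattice $\cM'$. Then $F(\cM,\sigma)\le F(\cM',P\sigma)$.
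\end{lemma}

\begin{proof}
Pass to the smaller squared norm $(1-\eps)|Pm|^2+\eps|m|^2$, and group the points of $\cM$ by their image under $P$. Divide the sum of $e^{-\eps|m+\sigma|^2/2}$ over one group by the sum of $e^{-\eps|m|^2/2}$ over $\cM\cap\ker P$. By Poisson summation the quotient is at most $1$ and tends to $1$ as $\eps\to0$. So $F$ converges to $F(P\cM,P\sigma)$, which is at most $F(\cM',P\sigma)$.
\end{proof}

Let $\cD\theta=(s_{ij},\nabla_i\omega)$. A \emph{current} $\sigma$ has one component $\sigma_e$ for each component of $\cD\theta$ on $B^+$. Its squared norm is $\sum\sigma_e^2/J_e$, where $J_e=K$ for the four strains and $J_e=\kappa$ for the two bending terms. If $\kappa=0$ the latter are omitted. Let $\cM_B$ be the lattice of integer currents with $\cD^*\sigma=0$ on $B$. For an integer \emph{source} $f=(f^1,f^2,f^\omega)$ supported in $B$, expansion of (\ref{vil}) gives
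\begin{equation}\label{dual}
\Psi_B(f):=\la\cos2\pi(f,\theta)\ra_B=F(\cM_B,\sigma_f).
\end{equation}
Here $\sigma_f$ is any integer solution of $\cD^*\sigma=f$ on $B$. One exists because sources can be led to the boundary. By Lemma \ref{mono}, $\Psi_B(f)$ increases in $K$ and $\kappa$ and decreases in $B$. In particular the limit $B\uparrow\ZZ^2$ exists.

\subsubsection*{Step 2: Separation of the Gaussian part}

Let $A=\sum_i\nabla_i^*\nabla_i$, so that $0\le A\le8$, and let $G_\ell=(A^2+\ell^{-4})^{-1}$. For finite $\Lambda\subset\ZZ^2$ and $a:\ZZ^2\to\RR$ define
\[
\Theta_\ell(a)=\sum_{q\in\ZZ^\Lambda}e^{-2\pi^2K(q,G_\ell q)}\cos2\pi(q,a),\qquad
\per a^2=\sum_{x,i,j}\operatorname{dist}(\nabla_i\nabla_ja(x),\ZZ)^2 .
\]
Thus $\Theta_\ell$ describes a gas of disclinations $q$ with biharmonic interaction, cut off at length $\ell$. Its dipoles are the dislocations. The main estimate is the following.

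\begin{prop}\label{gas}
There are $K_0$ and a sequence $\ell_j\to\infty$ such that for all $K\ge K_0$, all finite $\Lambda$, all $j$ and all $a$,
\[
\Theta_{\ell_j}(a)\ge\Theta_{\ell_j}(0)\exp\Big(-\frac{\per a^2}{2K}-\frac{2|\Lambda|}{\ell_j}\Big).
\]
\end{prop}

We now relate this to (\ref{dual}). A \emph{stress} is a current on $\ZZ^2$ whose bending components vanish. The Airy stress $\sigma(\chi)$ of a function $\chi$ is
\[
\sigma_{11}=\nabla_2^*\nabla_2^*\chi,\qquad\sigma_{22}=\nabla_1^*\nabla_1^*\chi,\qquad\sigma_{12}=\sigma_{21}=-\nabla_1^*\nabla_2^*\chi .
\]
It satisfies $\cD^*\sigma(\chi)=0$ and $\|\sigma(\chi)\|^2=\sum_{i,j}\|\nabla_i\nabla_j\chi\|^2=\|A\chi\|^2$. Let $\sigma_0$ be a finitely supported integer stress with $\cD^*\sigma_0=f$ on $B$. We claim that Proposition \ref{gas} implies, for $K\ge K_0$,
\begin{equation}\label{lower}
\Psi_B(f)\ge e^{-\cE(\sigma_0)/K},\qquad\cE(\sigma_0)=\inf_{\chi\in\ell^2}\|\sigma(\chi)+\sigma_0\|^2 .
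\end{equation}

To see this, put $t=\ell^{-4}$. Let $a\in\ell^2$ minimize $\|\sigma(a)+\sigma_0\|^2+t\|a\|^2$, and call the minimum $m_t$. Take $\Lambda$ so large that $\sigma(\chi)$ on $B^+$ depends only on $\chi|_\Lambda$. Equip $\RR^\Lambda\times\RR$ with the squared norm
\[
|(\chi,s)|^2=K^{-1}\min\big\{\|\sigma(\chi')+s\sigma_0\|^2+t\|\chi'\|^2:\ \chi'\in\ell^2,\ \chi'|_\Lambda=\chi\big\}.
\]
The map $(\chi,s)\mapsto(\sigma(\chi)+s\sigma_0)|_{B^+}$ is a contraction and sends $\ZZ^\Lambda\times\{0\}$ into $\cM_B$. If $G$ is the restriction of the kernel $G_\ell$ to $\Lambda\times\Lambda$, then
\[
K|(\chi,0)|^2=(\chi,G^{-1}\chi),\qquad K|(\chi,1)|^2=m_t+(\chi-a,G^{-1}(\chi-a)).
\]
Lemma \ref{mono} and Poisson summation therefore give
\[
\Psi_B(f)\ge e^{-m_t/2K}\,\Theta_\ell(a)/\Theta_\ell(0).
\]
Since $\sigma_0$ is integer valued, $\per a^2\le m_t$. As $\ell=\ell_j\to\infty$ we have $m_t\to\cE(\sigma_0)$, and (\ref{lower}) follows.

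\subsubsection*{Step 3: Decomposition of the covariance}

Put $p=K^{-1/2}$ and $V_\ell(\phi)=-\log\Theta_\ell(\phi/p)$. From now on, a \emph{potential} is a smooth function of $\phi|_\Lambda$ that is $p$-periodic in each coordinate. We write $D$ for derivatives in $\phi$ and regard Hessians as operators on $\ell^2(\ZZ^2)$. If $\zeta$ is a centered Gaussian field with covariance $\Gamma$, define
\[
e^{-\cR_\Gamma V(\phi)}=\mathbb E\,e^{-V(\phi+\zeta)} .
\]
Integrating term by term, we find for $L>\ell$
\begin{equation}\label{gamma}
V_L=\cR_\Gamma V_\ell,\qquad\Gamma=G_L-G_\ell,\qquad\Gamma^{-1}=\frac{(A^2+L^{-4})(A^2+\ell^{-4})}{\ell^{-4}-L^{-4}} .
\end{equation}
To start the iteration we split off a white noise, as in \cite{BPR}. For $L\ge1$ we have $G_L\ge1/65$, and
\begin{equation}\label{start}
V_L=\cR_{G_L-1/130}\Big(\sum_{x\in\Lambda}v(\phi_x)\Big),\qquad e^{-v(s)}=\sum_{q\in\ZZ}e^{-\pi^2q^2/(65p^2)}e^{2\pi iqs/p}.
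\end{equation}
Note that $\|v\|_{C^2}\to0$ as $p\to0$. In Section 4 we show that for $L=\ell^{5/4}$ each of the integrations (\ref{gamma}) has a uniformly convex Hamiltonian. Section 3 provides the estimates for one such integration.

\section{Consequences of the Helffer--Sj\"ostrand representation}

The symbol of $A$ satisfies $\hat A(k+iy)^2=\hat A(k)^2+O(|y||k|^3+|y|^4)$ for $k\in[-\pi,\pi]^2$ and $|y|\le1$. Hence $|\hat A(k+iy)^2+L^{-4}|\ge L^{-4}/2$ for $|y|\le c_0/L$, with some $c_0\in(0,1)$. A shift of contour gives $|G_L(x,y)|\le2L^4e^{-c_0|x-y|/L}$, after decreasing $c_0$.

In this section $L$ is large, and $\Gamma$ is a symmetric translation invariant operator with
\begin{equation}\label{assG}
L^{-4}\le\Gamma\le G_L,\qquad|\Gamma(x,y)|\le4L^4e^{-c_0|x-y|/L}.
\end{equation}
This covers the covariance in (\ref{start}), and the one in (\ref{gamma}) when $L=\ell^{5/4}$. Further, $V$ is a potential whose Hessian $H=D^2V$ satisfies, at every point,
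\begin{equation}\label{assV}
\|\Gamma^{1/2}H\Gamma^{1/2}\|\le\tfrac12,\qquad|H_{yz}|\le2e^{-|y-z|/L}.
\end{equation}
We write $\cR=\cR_\Gamma$ and
\[
\la f\ra_\phi=\mathbb E\big[f(\phi+\zeta)e^{-V(\phi+\zeta)}\big]\big/\mathbb E\big[e^{-V(\phi+\zeta)}\big].
\]

Let $\Gamma_\Lambda$ be the restriction of $\Gamma$ to $\Lambda\times\Lambda$. In the variables $\xi=\Gamma_\Lambda^{-1/2}\zeta|_\Lambda$ this measure has a Hamiltonian $S$ with $D_\xi^2S=1+\Gamma_\Lambda^{1/2}H\Gamma_\Lambda^{1/2}\ge\frac12$. Let $\mathcal L=-\Delta_\xi+D_\xi S\cdot D_\xi$. The Helffer--Sj\"ostrand formula \cite{He} reads
\[
\cov(g,f)=\big\la\big(D_\xi g,(\mathcal L+D_\xi^2S)^{-1}D_\xi f\big)\big\ra_\phi .
\]
The resolvent $N=(1+\mathcal L)^{-1}$ is a Markov operator, hence a contraction on $L^2$ and $L^\infty$. It acts componentwise on vector valued functions and commutes with $\Gamma$. Put $Q=\Gamma N$, so that $0\le Q\le\Gamma$. We expand the inverse in a Neumann series, as in \cite{CS}. Since $H$, $Df$ and $Dg$ are supported on $\Lambda$, this gives
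\[
\cov(g,f)=\sum_{k\ge0}(-1)^k\big\la(Dg,Q(HQ)^kDf)\big\ra_\phi .
\]
Now $D_y\la f\ra_\phi=\la D_yf\ra_\phi-\cov(D_yV,f)$ and $D\cR V=\la DV\ra_\phi$. Therefore
\begin{equation}\label{series}
D\la f\ra_\phi=\sum_{k\ge0}(-1)^k\la(HQ)^kDf\ra_\phi,\qquad D^2\cR V=\sum_{k\ge0}(-1)^k\la(HQ)^kH\ra_\phi .
\end{equation}

The first lemma contains the version of \cite[Lemma 3.2]{CDM} that we need. For a function $a$ on $\ZZ^2$, write
\[
\Phi_a(V)=\sup_\phi\,[V(\phi+a)+V(\phi-a)-2V(\phi)].
\]

\begin{lemma}\label{convex}
Suppose that $-J\le H\le J'$, where $J,J'\ge0$ are fixed translation invariant operators and $\|\Gamma J\|<1$. Then
\[
-J(1-\Gamma J)^{-1}\le D^2\cR V\le J',\qquad\Phi_a(\cR V)\le\Phi_a(V).
\]
\end{lemma}

\begin{proof}
For $h\in\ell^2$, the second formula in (\ref{series}) is equivalent to
\[
(h,D^2\cR V\,h)=\inf_w\big\la(h-Q^{1/2}w,H(h-Q^{1/2}w))+\|w\|^2\big\ra_\phi ,
\]
where $w$ runs over square integrable $\ell^2$-valued functions. The choice $w=0$ gives the upper bound. For the lower bound use $H\ge-J$ and put $w'=N^{1/2}w$, which has smaller norm than $w$. The infimum is then at least
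\[
\inf_{w'\in\ell^2}\big[\|w'\|^2-(h-\Gamma^{1/2}w',J(h-\Gamma^{1/2}w'))\big]=-(h,J(1-\Gamma J)^{-1}h).
\]
Finally, Jensen's inequality gives $\cR V(\phi\pm a)-\cR V(\phi)\le\la V(\cdot\pm a)-V\ra_\phi$. Add the two signs.
\end{proof}

\begin{lemma}\label{local}
Let $f$ be a potential with $|D_yf|\le2e^{-|y-x|/L}$ for some $x$ and all $y$. Put $\tilde f(\phi)=\la f\ra_\phi$. Then:
\begin{enumerate}
\item[(i)] $|D_y\tilde f|\le L^C\exp(-c|y-x|/(L\log L))$;
\item[(ii)] all partial derivatives of $\tilde f$ of order at most $4$ are bounded by $L^C\sup|f|$;
\item[(iii)] if $|f|\le2$, then $|D_yD_z\tilde f|\le L^C\exp(-c\max(|y-x|,|z-x|)/(L\log L))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We bound the $k$-th term of the first series in (\ref{series}) in two ways. Since $\|Q^{1/2}HQ^{1/2}\|\le\frac12$, it is at most $L^C2^{-k}$. Next put $\alpha=c_0/(2L)$ and consider the norm $\sup_{y,\phi}e^{\alpha|y-x|}|h_y(\phi)|$. By (\ref{assG}) and (\ref{assV}), $HQ$ multiplies this norm by at most $L^{10}$. So the $y$-component of the $k$-th term is also at most $2L^{10k}e^{-\alpha|y-x|}$. Use the second bound for $k\le\alpha|y-x|/(20\log L)$ and the first for larger $k$.

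(ii) As a law for $\psi=(\phi+\zeta)|_\Lambda$, our measure depends on $\phi$ only through the factor $e^{(\phi,Y)}$, where $Y=\Gamma_\Lambda^{-1}\psi$. So the derivatives of $\tilde f$ are joint cumulants of $f$ with components of $Y$. The logarithm of the Laplace transform of $Y_y$ has second derivative $(\Gamma_\Lambda^{-1})_{yy}-D_y^2\cR V$, evaluated at a shifted field. This is at most $L^C$, by (\ref{assG}) and by (i) applied to $D_yV$. Hence the centered moments of $Y_y$ of order at most $4$ are bounded by $L^C$.

(iii) Assume $|y-x|\ge|z-x|$. Apply Landau's inequality $\|h'\|_\infty^2\le4\|h\|_\infty\|h''\|_\infty$ to $D_y\tilde f$ as a function of $\phi_z$, and use (i) and (ii).
\end{proof}

\section{Proof of Proposition \ref{gas}}

We choose, in this order, a large exponent $b$, a large initial scale $\ell_0$, and a small upper bound for $p$. The constants $c,C$ do not depend on these choices or on $\Lambda$. For a scale $\ell\ge\ell_0$ set
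\[
r=\ell^{1.1},\qquad\delta=\ell^{-b},\qquad L=\ell^{5/4},\qquad J(\eps,\ell)=\eps A^2(1-\eps A^2G_\ell)^{-1}.
\]
For $0\le\eps\le\frac12$ and $\Gamma$ as in (\ref{gamma}), a computation with the symbols gives $\|\Gamma J(\eps,\ell)\|\le\eps$ and
\begin{equation}\label{J}
J(\eps,\ell)\le2\eps A^2,\qquad\partial_\eps J(\eps,\ell)\ge A^2,\qquad J(\eps,\ell)\big(1-\Gamma J(\eps,\ell)\big)^{-1}=J(\eps,L).
\end{equation}
Call a potential $U$ \emph{$(\delta,r)$-local at $x$} if
\[
|U|\le\delta,\qquad|D_yU|\le\delta e^{-|y-x|/r},\qquad|D_yD_zU|\le\delta e^{-(|y-x|+|z-x|)/r}.
\]
Call it \emph{invariant} if $U(\phi+g)=U(\phi)$ for every real affine function $g$ on $\ZZ^2$.

The induction hypothesis $\mathcal P(\ell,\eps)$ is that $V_\ell=W+\sum_{x\in\Lambda}U_x$, where each $U_x$ is $(\delta,r)$-local at $x$, and $W$ is an invariant potential with
\begin{gather}
-J(\eps,\ell)\le D^2W\le\eps A^2,\qquad\Phi_{pa}(W)\le\eps p^2\per a^2\ \text{ for all }a,\label{H1}\\
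|D_yD_zW|\le e^{-|y-z|/r}.\label{H2}
\end{gather}
We prove that $\mathcal P(\ell_0,0)$ holds, and that
\begin{equation}\label{step}
\mathcal P(\ell,\eps)\ \Longrightarrow\ \mathcal P(L,\eps')\qquad\text{whenever }\eps':=\eps+1/\ell\le1/400 .
\end{equation}
This suffices. Indeed, put $\ell_{j+1}=\ell_j^{5/4}$, so that $\sum_j1/\ell_j\le1/400$ for large $\ell_0$. Since $V_\ell$ is even, we obtain at every scale $\ell=\ell_j$
\[
2\big(V_\ell(pa)-V_\ell(0)\big)\le\Phi_{pa}(V_\ell)\le p^2\per a^2+4|\Lambda|\delta ,
\]
and the proposition follows.

\subsubsection*{Removal of the invariant part}

Fix $x\in\Lambda$ and let $g_0=1$, $g_1(z)=z_1-x_1$, $g_2(z)=z_2-x_2$. These functions are integer valued. Therefore
\[
P_if(\phi)=\int_0^1f(\phi+spg_i)\,ds
\]
defines commuting projections on potentials. They preserve locality. Put
\[
\bar U_x=P_0P_1P_2U_x,\qquad U_x'=U_x-\bar U_x,\qquad W'=W+\sum_x\bar U_x .
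\]
Then $\bar U_x$ is invariant and $(\delta,r)$-local, and $U'_x$ is $(2\delta,r)$-local.

For a function $h$, let $h^x$ be $h$ minus the affine function that agrees with $h$ at $x$, $x+e_1$ and $x+e_2$. Summing twice along lattice paths, we write $h^x(z)$ as a signed sum of at most $C(1+|z-x|)^2$ second differences $\nabla_i\nabla_jh(y)$, all with $|y-x|\le|z-x|+2$. With $|\nabla^2h(y)|^2=\sum_{i,j}|\nabla_i\nabla_jh(y)|^2$, invariance and locality give
\[
|D^2\bar U_x(h,h)|\le\delta\Big(\sum_ze^{-|z-x|/r}|h^x(z)|\Big)^2\le C\delta r^{10}\sum_ye^{-|y-x|/2r}|\nabla^2h(y)|^2 .
\]
Hence $|\sum_xD^2\bar U_x(h,h)|\le C\delta r^{12}\|Ah\|^2$.

Next take $h=a$, and in the signed sum replace each second difference by its representative modulo $\ZZ$ of least absolute value. This changes $a^x$ by an integer valued function. Call the result $\hat a^x$. By invariance and periodicity, $\bar U_x(\phi\pm pa)=\bar U_x(\phi\pm p\hat a^x)$. The same estimate, applied to $\hat a^x$, gives
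\[
\sum_x\Phi_{pa}(\bar U_x)\le C\delta r^{12}p^2\per a^2 .
\]
For large $b$ we have $C\delta r^{12}\le1/\ell$. By (\ref{J}), $W'$ then satisfies (\ref{H1}) with $\eps'$ in place of $\eps$.

\subsubsection*{One integration}

For $\tau\in[0,1]$ put $V^\tau=W'+\tau\sum_xU'_x$. Summing the locality bounds over $x$, we find
\begin{equation}\label{Vtau}
|D_yD_zV^\tau|\le2e^{-|y-z|/2r},\qquad\|\Gamma^{1/2}D^2V^\tau\,\Gamma^{1/2}\|\le2\eps'+C\delta r^4L^4\le\tfrac12 .
\end{equation}
So Section 3 applies to each $V^\tau$. Denote the corresponding expectation by $\la\cdot\ra_{\tau,\phi}$. Differentiation in $\tau$ gives
\[
V_L=W^++\sum_xU_x^+,\qquad W^+=\cR W',\qquad U_x^+(\phi)=\int_0^1\la U_x'\ra_{\tau,\phi}\,d\tau .
\]
Write $r_+=L^{1.1}$ and $\delta_+=L^{-b}=\delta^{5/4}$. For any given $c,C$ and $b$, if $\ell_0$ is large enough then
\begin{equation}\label{far}
L^C\exp\big(-cd/(L\log L)\big)\le\delta_+e^{-2d/r_+}\qquad\text{for all }d\ge r_+ .
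\end{equation}

The potential $W^+$ is invariant. By Lemma \ref{convex} and (\ref{J}), it satisfies (\ref{H1}) with $(\eps',L)$. In particular $\|D^2W^+\|\le128\eps'\le e^{-1}$, which gives (\ref{H2}) at the new scale for $|y-z|\le r_+$. For $|y-z|>r_+$ use (\ref{far}) and Lemma \ref{local}(i) with $f=D_zW'$.

It remains to show that $U_x^+$ is $(\delta_+,r_+)$-local. The gain comes from the next lemma, whose proof is given at the end of the section.

\begin{lemma}\label{osc}
For all $x$, $\tau$ and $\phi$ we have $|\la U'_x\ra_{\tau,\phi}|\le\delta^2L^C$.
\end{lemma}

Thus $|U_x^+|\le\delta^2L^C$. By Lemma \ref{local}(ii), the fourth derivatives of $U_x^+$ are at most $\delta L^C$. In the two variables $\phi_y,\phi_z$ we apply the interpolation inequality
\[
\|D^kh\|_\infty\le C\|h\|_\infty^{1-k/4}\|D^4h\|_\infty^{k/4}.
\]
It shows that $U_x^+$ and its first and second derivatives are at most $\delta^{3/2}L^C$. For large $b$ this is at most $e^{-2}\delta_+$. This proves the required bounds when $|y-x|,|z-x|\le r_+$. In the other cases they follow from Lemma \ref{local}(i),(iii) and (\ref{far}). We have proved (\ref{step}).

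For $\mathcal P(\ell_0,0)$ we use (\ref{start}) with $L=\ell_0$. Take $W=0$ and $U_x=\int_0^1\la v(\phi_x)\ra_{\tau,\phi}\,d\tau$, where now $V^\tau=\tau\sum_xv(\phi_x)$. Choose $p$ so small that $\|v\|_{C^2}\le\ell_0^{-2b}$. Then (\ref{assV}) holds, and Lemma \ref{local} and (\ref{far}) give the locality of $U_x$ as before. This proves the proposition. \qed

\subsubsection*{Proof of Lemma \ref{osc}}

In \cite[Lemma 4.1]{CDM}, integration by parts bounds the expectation of the non-convex term uniformly in the background field. We integrate by parts once on each of about $\log\ell$ length scales.

We have
\[
U'_x=(1-P_0)U_x+(1-P_1)P_0U_x+(1-P_2)P_0P_1U_x .
\]
So it is enough to treat a $(2\delta,r)$-local $f$ with $P_if=0$ for some $i$. Write $g=g_i$ and define
\[
f_0=f,\qquad f_j(\phi)=p\int_0^1s\,f_{j-1}(\phi+spg)\,ds .
\]
Then $P_if_j=0$, the derivative of $f_j$ in the direction $g$ is $\partial_gf_j=f_{j-1}$, and $f_j$ is $(2\delta p^j,r)$-local.

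\emph{The directions.} Fix a smooth $\eta:\RR^2\to[0,1]$ that equals $1$ on $[-1,1]^2$ and vanishes outside $[-2,2]^2$. Let $e$ be a coordinate vector along which $g$ is constant. Put $\rho_j=8^{j-1}\lceil\ell^{1.15}\rceil$, and let $k$ be the largest index with $\rho_k\le L$. Then $\frac1{25}\log\ell\le k\le\log L$. For $1\le j\le k$ define
\[
h_j(z)=g(z)\Big[\eta\Big(\frac{z-x}{\rho_j}\Big)-\eta\Big(\frac{z-x}{\rho_j}-4e\Big)\Big].
\]
This function equals $g$ on $x+[-\rho_j,\rho_j]^2$, vanishes outside $x+[-6\rho_j,6\rho_j]^2$, and satisfies $(h_j,g)=0$. Its differences of order $n\le4$ are bounded by $C\rho_j^{1-n}$. By (\ref{gamma}) we have $\Gamma^{-1}\le4(A^2+\ell^4A^4+L^{-4})$. Since $\ell\le\rho_j\le L$, it follows that
\begin{equation}\label{cap}
(h_j,\Gamma^{-1}h_j)\le C .
\end{equation}
This is where the dimension enters. Since $\rho_1/r\ge\ell^{0.05}$, locality also gives
\begin{equation}\label{tail}
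|\partial_{h_j}f_j-f_{j-1}|=|\partial_{h_j-g}f_j|\le\delta^2 .
\end{equation}

We realize $\zeta$ on a finite set $\Lambda'\supset\Lambda$ that contains the supports of all $h_j$ and $\Gamma^{-1}h_j$. Then $\Gamma_{\Lambda'}^{-1}h_j=\Gamma^{-1}h_j$. Let
\[
S(\zeta)=\tfrac12(\zeta,\Gamma_{\Lambda'}^{-1}\zeta)+V^\tau(\phi+\zeta),\qquad X_j=\partial_{h_j}S,\qquad S_{mj}=D^2S(h_m,h_j).
\]
By (\ref{Vtau}) and (\ref{cap}), $|S_{jj}|\le C$.

Let $m<j$. Then $h_j=g$ within distance $2\rho_m$ of the support of $h_m$. The operator $\Gamma^{-1}$ is a polynomial of degree $4$ in $A$, and $Ag=0$. Hence $(h_m,\Gamma^{-1}h_j)$ is a multiple of $(h_m,g)=0$. By invariance, $D^2W'(h_m,h_j)=D^2W'(h_m,h_j-g)$, and by (\ref{Vtau}) this is at most $\delta$ in absolute value. The terms $U'_y$ contribute at most $\delta L^C$ in total. Thus
\begin{equation}\label{off}
|S_{mj}|\le\delta L^C\quad(m\ne j),\qquad(S_{mj})_{m,j\le k}\le C_1\,\mathrm{Id},
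\end{equation}
with an absolute constant $C_1\ge1$, provided $b$ is large.

\emph{Moments.} We drop the subscripts of $\la\cdot\ra_{\tau,\phi}$. For $\lambda\in\RR^k$, translation invariance of Lebesgue measure and (\ref{off}) give
\[
1=\Big\la e^{S(\zeta)-S(\zeta-\sum\lambda_jh_j)}\Big\ra\ge\la e^{\lambda\cdot X}\ra\,e^{-C_1|\lambda|^2/2}.
\]
Let $I\subset\{1,\dots,k\}$. Average over independent centered Gaussians $\lambda_j$, $j\in I$, of variance $1/(2C_1)$, with the other $\lambda_j$ equal to zero. This yields $\la\exp(\sum_{j\in I}X_j^2/4C_1)\ra\le2^{|I|/2}$. Since $|s|\le e^{s^2}$, we obtain
\begin{equation}\label{mom}
\Big\la\prod_{j\in I}|X_j|\Big\ra\le C_2^{|I|}\le L^C,\qquad C_2=\sqrt{8C_1}.
\end{equation}

\emph{Integration by parts.} Put $\Pi_j=X_1\cdots X_j$ and $\Pi_0=1$. Then
\[
\la\partial_{h_j}f_j\,\Pi_{j-1}\ra=\la f_j\Pi_j\ra-\sum_{m<j}\Big\la f_jS_{mj}\prod_{n<j,\,n\ne m}X_n\Big\ra .
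\]
By (\ref{tail}), (\ref{off}) and (\ref{mom}), it follows that $|\la f_{j-1}\Pi_{j-1}\ra-\la f_j\Pi_j\ra|\le\delta^2L^C$. Summing over $j$ gives
\[
|\la f\ra|\le2\delta(C_2p)^k+\delta^2L^C .
\]
If $C_2p\le e^{-25b}$, then $(C_2p)^k\le\delta$, and the lemma follows. \qed

\section{Proof of Theorem \ref{main}}

\subsubsection*{The solid}

Write $f\sim f'$ if $f-f'=\cD^*\sigma$ for a finitely supported integer stress $\sigma$. Let $E_1(x)$, $E_2(x)$, $\Omega(x)$ be the unit sources for $u_1(x)$, $u_2(x)$, $\omega(x)$. The four unit stresses at $x$ show that
\[
E_i(x+e_i)\sim E_i(x),\qquad E_2(x+e_1)-E_2(x)\sim\Omega(x)\sim E_1(x)-E_1(x+e_2).
\]
It follows that all $\Omega(x)$ are equivalent. A source $f$ with $\sum f^1=\sum f^2=0$ is therefore equivalent to a multiple of $\Omega(0)$, and hence to all its own translates. So we can choose $\sigma_0$ in (\ref{lower}) with $\cD^*\sigma_0=f-f'$, where $f'$ is a translate of $f$ supported outside $B$.

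We estimate $\cE(\sigma_0)$ in Fourier space. Let $d_j=e^{ik_j}-1$ and
\[
|\hat s|^2=|d_1\hat u_1|^2+|d_2\hat u_2|^2+|d_1\hat u_2-\hat\omega|^2+|d_2\hat u_1+\hat\omega|^2 .
\]
Because $|d_1\hat u_2||d_2\hat u_1|=|d_1\hat u_1||d_2\hat u_2|$, we have
\[
|d_1\hat u_2|^2+|d_2\hat u_1|^2\le|d_1\hat u_2+d_2\hat u_1|^2+|d_1\hat u_1|^2+|d_2\hat u_2|^2\le2|\hat s|^2 .
\]
This gives Korn's inequality $\hat A(k)|\hat u|^2+|\hat\omega|^2\le C|\hat s|^2$. So for $k\ne0$ the symbol $M(k):\mathbb C^3\to\mathbb C^4$ of the strain is injective. Its range is the orthogonal complement of the symbol of the Airy stress. Hence $\cE(\sigma_0)$ is the quadratic form with symbol $(M^*M)^{-1}$, evaluated at $f-f'$. We conclude from (\ref{lower}) that
\[
\Psi_B(f)\ge\exp\Big(-\frac CK\Big[\sum_i(f^i,A^{-1}f^i)+\|f^\omega\|^2\Big]\Big).
\]
The bracket equals $1$ for $f=\Omega(0)$ and $2$ for $f=\Omega(x)-\Omega(0)$. For $f=E_1(x)-E_1(0)$ it is the effective resistance between $0$ and $x$, which is comparable to $\log(1+|x|)$. This proves the lower bounds in (a).

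For the upper bound let $h$ be a real function supported in $B$, and put $\sigma_h=K\cD(h,0,0)$. If $\cD^*\sigma=f$ on $B$, then
\[
|\sigma|^2=|\sigma-\sigma_h|^2+2(f^1,h)-K\|\nabla h\|^2 .
\]
Since $F\le1$, (\ref{dual}) gives $\Psi_B(f)\le\exp(-(f^1,h)+K\|\nabla h\|^2/2)$. Optimizing over $h$ and letting $B\uparrow\ZZ^2$ yields $T(x)\le(1+|x|)^{-c/K}$.

\subsubsection*{The hexatic phase and the liquid}

The currents in $\cM_B$ with only bending components form the lattice that is dual to the Villain model with coupling $\kappa$ and zero boundary values. By Lemma \ref{mono}, $O(x)$ is at least the two-point function of that model. Fr\"ohlich and Spencer \cite{FS} proved that for some $\kappa_0\ge1$, and hence for all $\kappa\ge\kappa_0$, this two-point function is at least $c(1+|x|)^{-C}$ in infinite volume.

For the upper bounds we combine the complex shift of \cite{MS} with a percolation expansion, in the spirit of \cite{ISV}. Let $\gamma_K=2\sum_{n\ge1}e^{-n^2/2K}$ be small. Write $w_K=(1-\gamma_K)+\tilde w$, so that $0\le\tilde w\le2\gamma_K$, and expand the product over the strains. Call $z$ \emph{open} if $\tilde w$ is chosen for at least one strain at $z$. Given the spins, the sites are open independently, each with probability at most $8\gamma_K$. So the open set is dominated by Bernoulli percolation with this parameter. Join each open $z$ to $z+e_1$ and $z+e_2$. For $K\le K_1$ small, the resulting clusters have exponential tails. We now condition on the choices made in the expansion.

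If the cluster of $0$ lies in $B$ and does not contain $x$, then adding a constant to $u_1$ on that cluster preserves the conditional law. The conditional expectation of $\cos2\pi(u_1(x)-u_1(0))$ then vanishes. Hence $T(x)\le Ce^{-c|x|}$ for every $\kappa$. If also $\kappa\le K_1$, we expand the bending terms in the same way and apply (\ref{rot}) on the cluster of $0$. This gives $O(x)\le Ce^{-c|x|}$ and proves (c).

Now let $\kappa\ge\kappa_0$. Let $h$ be constant on clusters and supported in $B$. Apply (\ref{rot}) with parameter $\lambda h(z)$ at each site $z$. This changes no strain at an open site, and it replaces $w_\kappa(\nabla_i\omega)$ by $w_\kappa(\nabla_i\omega+\lambda\nabla_ih)$. The transformed integral is constant in real $\lambda$ and entire, so we may take $\lambda$ imaginary. By (\ref{vil}), $|w_\kappa(s+iy)|\le e^{2\pi^2\kappa y^2}w_\kappa(s)$. Optimizing over $\lambda$, we bound the conditional expectation of $\cos2\pi(\omega(x)-\omega(0))$ by
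\begin{equation}\label{mcb}
\exp\Big(-\frac{(h(0)-h(x))^2}{2\kappa\|\nabla h\|^2}\Big).
\end{equation}

Let $Y_j$ be the minimum of $\|\nabla h\|^2$ over the functions that are constant on clusters, equal to $1$ for $|z|_\infty\le2^j$, and equal to $0$ for $|z|_\infty\ge2^{j+1}$. Put $Y_j=\infty$ if there is no such function. Consider the even $j\ge j_0$ with $2^{j+1}\le|x|_\infty$. Adding the minimizers with weights $1/Y_j$ turns (\ref{mcb}) into $\exp(-\sum_j1/(2\kappa Y_j))$. This is increasing in the open set, so we may pass to Bernoulli percolation, where these $Y_j$ are independent.

To bound $Y_j$, take a function $h^0$ with values in $[0,1]$ and slope at most $C2^{-j}$, equal to $1$ for $|z|_\infty\le2^j$ and to $0$ for $|z|_\infty\ge\frac32 2^j$. Let $h(z)$ be the maximum of $h^0$ on the cluster of $z$. This function is admissible with probability tending to $1$ as $j\to\infty$. Its gradient on an edge is at most $C2^{-j}$ times one plus the diameters of the two adjacent clusters. So its expected energy on the annulus is bounded. For suitable $j_0$ we therefore have $Y_j\le C$ with probability at least $\frac12$. Each $j$ then contributes a factor of at most $\frac12(1+e^{-c/\kappa})$, and $O(x)\le C(1+|x|)^{-c/\kappa}$. This completes the proof. \qed

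\subsection*{Examples}

\begin{enumerate}
\item[(a)] Let $K=\beta$ and $\kappa=\varrho\beta$, where $\beta$ is the inverse temperature and $\varrho>\max(1,\kappa_0/K_1)$ is fixed. The model is liquid for $\beta\le K_1/\varrho$, hexatic for $\kappa_0/\varrho\le\beta\le K_1$, and solid for $\beta\ge K_0$. Since $O(x)$ increases with $\beta$, there are two critical values $0<\beta_1<\beta_2<\infty$. Exponential decay of $O$ ends at $\beta_1$, and $O$ ceases to tend to zero at $\beta_2$. So the crystal melts in two steps.

\item[(b)] Replace $K\sum_{i,j}(s_{ij}-n_{ij})^2$ in (\ref{ham}) by any quadratic form in $s-n$ whose least eigenvalue is $K\ge K_0$. This makes the norm on currents smaller. By Lemma \ref{mono}, the lower bounds in Theorem \ref{main}(a) remain valid. This covers general elastic constants at low temperature.

\item[(c)] For $\kappa=0$ the integer Airy function has weight $\exp(-\|A\chi\|^2/2K)$. This is Nelson's Laplacian roughening model \cite{Ne}. Theorem \ref{main}(a) includes this case, in which the rotations have no stiffness of their own and their order is produced entirely by elasticity.
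\end{enumerate}

\end{document}
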